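# The stable limit of Witten's r-spin class and strata of differentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Basalaev, Dunin-Barkowski and Natanzon showed that certain coefficients of the $A_N$ Frobenius potentials, whose indices are bounded or at bounded distance from $N$, stabilize as $N\to\infty$. We extend this stabilization to algebraic cycles in every genus. The limit is the class of a stratum of residueless meromorphic differentials. The case without poles proves the conjecture of Janda, Pandharipande, Pixton and Zvonkine on holomorphic differentials. The same method shows that Witten's $r$-spin class is tautological in the Chow ring.

## 1. Introduction

We work over $\mathbb C$, and Chow groups have rational coefficients. For $0\le a_i\le r-2$, Witten's class
$$W^r_{g,n}(a_1,\dots,a_n)\in A^D(\overline{\mathcal M}_{g,n}),\qquad D=\frac{(r-2)(g-1)+\sum a_i}{r},$$
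was constructed as an algebraic cycle in [PV]. It vanishes unless $D$ is an integer. Its genus zero integrals form the $A_{r-1}$ Frobenius potential.

Now let $a\in\mathbb Z^n$ satisfy $\sum a_i=2g-2$ and $a_i\ne-1$, and let $p$ be the number of negative entries. Write $a\bmod r$ for the vector in which each negative $a_j$ is replaced by $r+a_j$. Let $\mathcal H^{\rm res}_g(a)\subset\mathcal M_{g,n}$ be the locus of curves carrying a differential with divisor $\sum a_ix_i$ and with all residues zero. It has codimension $g-1+p$.

**Theorem A.** *For all sufficiently large $r$, the class*
$$r^{g-1+p}\,W^r_{g,n}(a\bmod r)\in A^{g-1+p}(\overline{\mathcal M}_{g,n})$$
*is a polynomial in $r$. Its constant term is $(-1)^g\,[\overline{\mathcal H}{}^{\rm res}_g(a)]$. If $g=0$, the polynomial is constant.*

**Theorem B.** *For every $r\ge2$ and all $0\le a_i\le r-2$, the class $W^r_{g,n}(a)$ lies in the tautological subring of the Chow ring of $\overline{\mathcal M}_{g,n}$.*

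### Previous results

* For $p=0$, Pandharipande, Pixton and Zvonkine proved polynomiality in cohomology [PPZ2]. The value of the constant term is Conjecture A.1 in the appendix to that paper, written with Janda. A proof by localization for logarithmic gauged linear sigma models was announced as work in progress in [CJRS]. To my knowledge it has not appeared, and the statement is still listed as a conjecture in [HPS]. Theorem A proves it, in the Chow ring.
* For $p>0$, Buryak, Rossi and Zvonkine proved that the residueless strata form a partial cohomological field theory related to the KP hierarchy [BRZ]. For $g=0$ and exactly two nonnegative entries, the numbers in Theorem A are, up to normalization, the stable coefficients of [BDN]. I know of no earlier statement of Theorem A with $p>0$ in positive genus.
* Witten's class is tautological in cohomology [PPZ1]. That proof uses Teleman's classification, which is topological. The Chow statement is posed as an open question in [PPZ2, §0.3] and [Pa, §2.5]. Theorem B answers it. The proof expresses Witten's class through holomorphic strata, as anticipated in [CJRS] and [HPS].

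By Theorem A and [FSZ], every integral of $\psi$-classes over a residueless stratum is computed by the Gelfand–Dickey hierarchies.

### Method

Theorem A concerns the same range of indices as [BDN]. We treat all the $A_{r-1}$ theories together and look for structure independent of $r$. Here that structure comes from the fact that the potential $x^r$ is the pullback of the linear function $y$ under $y=x^r$. We construct one operator $\theta$, independent of $r$, which sends the cycle of $r$-th powers of sections to Witten's class. That cycle is an ordinary Gromov–Witten cycle of a root stack, so the degeneration argument of Tseng and You [TY] (see also [FWY]) applies to it. The use of maps to large projective spaces in place of the Picard stack is borrowed from [BHPSS].

## 2. Preliminaries

### 2.1. Localized pullbacks

A *datum* $(Z,E,\sigma)$ on a Deligne–Mumford stack $Y$ consists of:

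* a closed substack $Z\subset Y$ with ideal $I$;
* a vector bundle $E$ on $Z$ with a surjection $E^\vee\to I/I^2$;
* a section $\sigma$ of $E^\vee$ whose image in $I/I^2$ is zero.

The normal cone of $Z$ then lies in $\{\sigma=0\}\subset E$. Specialization to the normal cone, followed by the localized Gysin map of Kiem and Li [KL], gives
$$[E,\sigma]:A_k(Y)\longrightarrow A_{k-\operatorname{rk}E}(Z(\sigma)),$$
where $Z(\sigma)\subset Z$ is the zero locus of $\sigma$.

Recall the definition of the Kiem–Li map. On cycles lying over $Z(\sigma)$ it is the usual Gysin map. For other cycles, blow up $Z(\sigma)$, so that $\sigma$ becomes a surjection onto a line bundle. Apply the Gysin map of its kernel to the strict transform, intersect with minus the exceptional divisor, and push forward.

Data pull back along morphisms to $Y$, and $[E,\sigma]$ is bivariant: it commutes with proper pushforward, flat pullback, Chern classes and Gysin pullbacks [KL, KO, KP]. In particular, it respects supports. For $\sigma=0$ it is the usual refined pullback.

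The definition gives the following **excess formula**. Suppose $Y$ and $Z$ are smooth. Then $\sigma$ descends to the excess bundle $\bar E=E/N_{Z/Y}$. If it is transverse to zero as a section of $\bar E^\vee$, then
$$[E,\sigma][Y]=(-1)^{\operatorname{rk}\bar E}\,[Z(\sigma)].\tag{1}$$

**Lemma 1.** *Let $Z\subset Y_1\subset Y$ be closed substacks with ideals $I\supset I_1$. Let $F$ be a vector bundle on $Y_1$ with a surjection $F^\vee\to I_1/I_1^2$. Let $(Z,F|_Z\oplus G,(\sigma_F,\sigma_G))$ be a datum on $Y$ compatible with this surjection. Then $(Z,G,\sigma_G)$ is a datum on $Y_1$, and*
$$[F\oplus G,(\sigma_F,\sigma_G)]=[G,\sigma_G]\circ[F,0]$$
*as maps to $A_*(Z(\sigma_G))$.*

*Proof.* The first claim follows by reducing modulo $I_1$.

Let $\mathcal Y\to\mathbb A^1_\lambda$ be the deformation of $Y$ to the normal cone of $Y_1$. The ideal $\mathcal I$ of $Z\times\mathbb A^1$ in $\mathcal Y$ is generated by $I$ and $\lambda^{-1}I_1$. Map $F^\vee$ to $\mathcal I/\mathcal I^2$ by $\lambda^{-1}$ times the given map, and map $G^\vee$ by the given map. The sum is surjective and kills $(\lambda\sigma_F,\sigma_G)$. This defines a datum on $\mathcal Y$ whose zero locus lies in $Z(\sigma_G)\times\mathbb A^1$.

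Compare the fibres $\lambda=1$ and $\lambda=0$. For $\alpha\in A_*(Y)$ we get
$$[F\oplus G,(\sigma_F,\sigma_G)]\,\alpha=[F\oplus G,(0,\sigma_G)]\,\operatorname{sp}(\alpha).$$
The datum on the right extends from the normal cone to the whole total space of $F$. There $\operatorname{sp}(\alpha)$ is the flat pullback of $[F,0]\alpha$. For an integral $Y_2\subset Y_1$, the normal cone of $Z\cap Y_2$ in $F|_{Y_2}$ is the fibre product of $F$ with its normal cone in $Y_2$. By the definition of the Kiem–Li map, the factor $F$ cancels, leaving $[G,\sigma_G][Y_2]$. ∎

### 2.2. Witten's class

For a line bundle $L$ on a family of curves $\pi$, let $S(L)$ be the space of pairs consisting of a point of the base and a section $s$ of $L$ on the fibre. Choose a resolution $R\pi_*L=[F^0\xrightarrow{\partial}F^1]$. Then $S(L)$ is the zero locus of $\partial s$ in $\operatorname{Tot}F^0$. Over a smooth base, put $[S(L)]^{\rm vir}=[F^1,0][\operatorname{Tot}F^0]$.

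For $0\le b_i\le r-2$, let $\epsilon:\overline{\mathcal M}{}^{1/r}\to\overline{\mathcal M}_{g,n}$ parametrize roots $L^r\cong\omega(-\sum b_ix_i)$ on curves twisted at the nodes. On $S(L)$, the map
$$H^1(L)\to H^1(\omega)=\mathbb C,\qquad \xi\mapsto rs^{r-1}\xi,$$
defines a section $\sigma_W$ of $(F^1)^\vee$. By Serre duality it vanishes exactly where $s=0$. Put
$$c^r(b)=\epsilon_*\big([F^1,\sigma_W][\operatorname{Tot}F^0]\big).$$
By [CLL], this recovers the class of [PV]. In the normalization of [PPZ2],
$$W^r_{g,n}(b)=(-1)^D\,r^{1-g}\,c^r(b).\tag{2}$$

### 2.3. Strata of differentials

For $\sum\mu_i=2g-2$, let $\mathcal H_g(\mu)\subset\mathcal M_{g,n}$ be the locus where $\omega(-\sum\mu_ix_i)$ is trivial, with its natural scheme structure. We use three known facts.

* **(S1)** $\mathcal H_g(\mu)$ is smooth. Its codimension is $g-1$ if all $\mu_i\ge0$, and $g$ otherwise [Po, FP, Sc].
* **(S2)** The residues define a submersion from the space of differentials of type $\mu$ to the hyperplane given by the residue theorem. This follows from period coordinates.
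* **(S3)** For $\mu\ge0$, the class $[\overline{\mathcal H}_g(\mu)]$ is tautological in the Chow ring. See [Sa], or the appendix of [FP] together with [HS, BHPSS].

A *twisted trivialization* of a line bundle on a nodal curve is a nonzero meromorphic section on each component of the normalization. We require that zeros and poles occur only at preimages of nodes, and that the two orders at each node sum to zero. These arise in two standard ways.

* **(T1)** Given a one-parameter smoothing and a trivialization on the generic fibre, rescale it along each component of the special fibre by a power of the parameter. The limits form a twisted trivialization.
* **(T2)** Consider a stable map to the total space of a line bundle, relative to the zero section, with contact orders $\kappa_e$ at points $q_e$. After collapsing the target and stabilizing, it gives a section $\eta$ of the pulled-back bundle $N$. Then $N(-\sum\kappa_eq_e)$ has a twisted trivialization that agrees with $\eta$ on every component where $\eta\not\equiv0$.

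For (T2), each component maps to one level of the expanded target and so defines a meromorphic section. Predeformability gives opposite orders at nodes. On a component contracted by stabilization, $N$ is trivial, so the orders sum to zero and the property survives.

The next lemma is a variant of the dimension count in [FP].

**Lemma 2.** *Let $a$ be as in Theorem A. Consider the singular stable curves on which $\omega(-\sum a_ix_i)$ has a twisted trivialization with zero residue at every marking. This locus has dimension less than $2g-2+n-p$.*

*Proof.* Fix the dual graph and the orders at the nodes; there are countably many choices. A component of the normalization of genus $g_v$, with $n_v$ special points and $p_v$ marked poles, carries a differential of fixed type. By (S1) and (S2), it varies in dimension at most $2g_v-2+n_v-p_v$. The inequality is strict if the differential has a pole at a node. These bounds sum to $2g-2+n-p$. At each node the orders of the two differentials sum to $-2$, so at least one inequality is strict. ∎

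## 3. An operator independent of r

Fix $a\in\mathbb Z^n$ and write $M=\overline{\mathcal M}_{g,n}$. Let $B=\mathbb P^m\times\mathbb P^m$ and $\mathcal N=\mathcal O(1,-1)$, where $m$ exceeds the codimension of the Witten class under study.

On the universal curve over $M$, take
$$N_2=\omega_{\log}^k,\qquad N_1=N_2\otimes\omega\big(-\textstyle\sum a_ix_i\big),$$
with $k$ so large that both are relatively very ample and have no $H^1$. Let
$$V\subset(\pi_*N_1)^{\oplus(m+1)}\oplus(\pi_*N_2)^{\oplus(m+1)}$$
be the open substack where both tuples are base point free. Its complement has codimension at least $m$ in each fibre. We may therefore identify $A^j(V)=A^j(M)$ for $j<m$.

A point of $V$ defines a map $f:C\to B$ of a fixed degree $\beta\neq0$, together with an isomorphism $f^*\mathcal N\cong\omega(-\sum a_ix_i)$. Let $U\subset\overline{\mathcal M}_{g,n}(B,\beta)$ be the open substack where the pointed domain is stable and
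$$H^1(f^*\mathcal O(1,0))=H^1(f^*\mathcal O(0,1))=0.$$
By the Euler sequence, $U\to M$ is smooth, and the derivative
$$\delta:H^0(f^*T_B)\to H^1(\mathcal O_C)$$
of $f\mapsto f^*\mathcal N$ is surjective. On the universal curve over $U$, put
$$N=f^*\mathcal N,\qquad K=N\big(\textstyle\sum a_ix_i\big).$$

A prime will denote base change along $V\to M$. The map $V\to U$ gives a section $V\subset U'$ of the smooth morphism $U'\to V$, with normal bundle $T=\pi_*f^*T_B$. Over this section, $K=\omega$. For $\eta\in H^0(\omega)$, define $\sigma_\eta\in T^\vee$ by the Serre pairing
$$\sigma_\eta(\tau)=\langle\delta\tau,\eta\rangle.$$
The map $\eta\mapsto\sigma_\eta$ is injective because $\delta$ is surjective.

**Lemma 3.** *Let $Y\to U'$ be a morphism, and let $Z\subset Y|_V$ be closed, with ideal $I$ in $Y$. Let $\eta$ be a section of $K=\omega$ over $Z$. Locally on $Z$, the obstruction to extending $\eta$ to a section of $K$ over the first-order neighbourhood of $Z$ is the image of $\sigma_\eta$ in*
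$$I/I^2=R^1\pi_*\omega\otimes I/I^2.$$

*Proof.* The section $\eta$ extends as a section of $\omega$, since $\pi_*\omega$ is locally free and commutes with base change. The obstructions for $K$ and for $\omega$ differ by the cup product of $\eta$ with the class of $K\otimes\omega^{-1}$ in $R^1\pi_*\mathcal O\otimes I/I^2$. That class is the image of $\delta$. ∎

The universal section over $S(K)'|_V$ does extend to $S(K)'$. Hence $(S(K)'|_V,T,\sigma_\eta)$ is a datum on $S(K)'$, with zero locus $V$. Flat pullback followed by $[T,\sigma_\eta]$ defines
$$\theta:A_*(S(K))\to A_*(V).$$

**Proposition 4.** *Let $0\le b_i\le r-2$, with $r$ dividing $2g-2-\sum b_i$. Let $U^{1/r}\to U$ parametrize roots $L^r\cong K(-\sum b_ix_i)$. Let $\varphi:S(L)\to S(K)$ be the map $s\mapsto\eta=s^r$. Then*
$$c^r(b)=\theta\big(\varphi_*[S(L)]^{\rm vir}\big).$$

*Proof.* The stack $U^{1/r}$ is smooth, and it is proper and flat over $U$. The map $\varphi$ is homogeneous and sends only the zero section to zero, so it is proper.

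Choose a resolution $F^\bullet$ of $R\pi_*L$ on $U^{1/r}$. Put $Y=(\operatorname{Tot}F^0)'$ and
$$Z=S(L)'\cap Y|_V.$$
Then $(F^1\oplus T)^\vee$ surjects onto the conormal sheaf $I/I^2$ of $Z$.

The obstruction to extending $s$ from $Z$ to its first-order neighbourhood is represented by $\partial s\in F^1\otimes I/I^2$. The obstruction to extending $s^r$ is obtained by multiplying by $rs^{r-1}$, so it is the image of $\sigma_W$ in $I/I^2$. By Lemma 3, it is also the image of $\sigma_\eta$. Thus
$$(Z,\ F^1\oplus T,\ (\sigma_W,-\sigma_\eta))$$
is a datum on $Y$.

Apply Lemma 1 to $[Y]$ in two ways. With $Y_1=Y|_V$, we get $[F^1,\sigma_W][Y|_V]$, whose pushforward to $V$ is $c^r(b)$. With $Y_1=S(L)'$, we get $[T,-\sigma_\eta][S(L)']^{\rm vir}$. The sign of the cosection does not affect this class, and by bivariance its pushforward is $\theta(\varphi_*[S(L)]^{\rm vir})$. ∎

## 4. The cycle of r-th powers

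Suppose $r$ divides $\deg N$. Using roots $L^r\cong N$, define
$$\Xi_r=(s\mapsto s^r)_*[S(L)]^{\rm vir}\in A_*(S(N)).$$

Let $X$ be the projective completion of $\operatorname{Tot}\mathcal N$, with zero section $B$. Let $X_r$ be its $r$-th root stack along $B$. Then $S(N)$ is the open substack of $\overline{\mathcal M}_{g,n}(X,\beta)$ of maps that avoid infinity and project into $U$. Its preimage in $\overline{\mathcal M}_{g,n}(X_r,\beta)$, with untwisted markings, is $S(L)$.

The two virtual classes on $S(L)$ agree. Indeed, away from infinity $X_r$ is the total space of the universal root over the gerbe of $r$-th roots of $\mathcal N$. Maps to this gerbe are unobstructed over $U$, and the relative obstruction theory is given by $R\pi_*L$.

Degenerate $X$ to the normal cone of $B$, and take the $r$-th root along the strict transform of $B\times\mathbb A^1$. The special fibre is $X\cup P_r$. Here $P$ is a second copy of $X$, with sections $B_0$ and $B_\infty$. It is rooted along $B_0$, and $B_\infty$ is glued to $B\subset X$. The cycle form of the degeneration formula [Li, AF], as used in [TY, FWY], gives over $S(N)$
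$$\Xi_r=\sum_\Gamma\frac{\prod_e\kappa_e}{|\operatorname{Aut}\Gamma|}\ \mathrm{gl}_{\Gamma*}\,\Delta^!\Big(\prod_v[\overline{\mathcal M}_v(X,B)]^{\rm vir}\times\prod_w[\overline{\mathcal M}_w(P_r,B_\infty)]^{\rm vir}\Big).\tag{3}$$

The sum is over connected bipartite graphs with genera, degrees, markings and contact orders $\kappa_e>0$. We call the $v$ *effective vertices* and the $w$ *bubble vertices*. The map $\Delta^!$ matches evaluations at the edges. The map $\mathrm{gl}_\Gamma$ glues, collapses $P_r$ to $B$, and stabilizes. The graphs belong to a finite set independent of $r$, and the $B_0$-degree of each bubble vertex must be divisible by $r$.

Formula (3) comes from restricting the virtual class of the moduli space of the whole degeneration to two fibres. It therefore holds in the Chow group of any closed substack of $S(N)$ containing the image of that moduli space.

Let $P_w(r)$ be the pushforward of $[\overline{\mathcal M}_w(P_r,B_\infty)]^{\rm vir}$ to the corresponding space of stable maps to $B$. If that space is unstable, push forward to $B$ itself.

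Call a class on a space of stable maps to $B$ *tautological* if it is a linear combination of classes of the following form. Take a monomial in $\psi$-classes and evaluation classes on a stable graph stratum, cap it with the virtual class, and push forward by gluing and forgetting markings. Such classes are preserved by gluing, forgetting, and multiplication by $\psi$-classes and evaluation classes; see [Ba].

**Lemma 5.**

1. *For every $r$, the class $P_w(r)$ is tautological.*
2. *Suppose $w$ has $B_0$-degree zero and nonzero degree in $B$. For large $r$, the class $P_w(r)$ is a polynomial in $r$ with zero constant term. It vanishes if $w$ has genus zero.*

*Proof.* We use the localization formula for the fibrewise $\mathbb C^*$-action on $P_r$ [JPPZ, §3; TY, §3.2], with equivariant parameter $t$. A fixed locus consists of vertices over $B_0$, fibre covers of degrees $d_e$, and possibly a rubber part over $B_\infty$. The rubber part contributes a constant times $1/(-t-\psi_\infty)$.

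A stable vertex $u$ over $B_0$ contributes the Chern classes $c_i(-R\pi_*L)$ on a space of stable maps to $B$ with an $r$-th root of $\mathcal N$. Let $\epsilon$ forget the root, and put
$$\hat c_i=r^{2i-2g_u+1}\,\epsilon_*\big(c_i(-R\pi_*L)\cap[\ \cdot\ ]^{\rm vir}\big).$$
These classes are tautological by [JPPZ, §2]. In the setting of part 2 they are polynomial in $r$ for large $r$ [JPPZ, Corollary 11].

*Part 2* is the computation of [TY]. There are no orbifold markings, and the $d_e$ are bounded, so for large $r$ there are no unstable vertices over $B_0$. The factor of a stable vertex, after pushforward, is
$$\frac1t\sum_{i\ge0}(tr)^{g_u-i}\,\hat c_i\ \prod_{e\ni u}\frac{d_e}{1+(\mathrm{ev}_e^*c_1(\mathcal N)-d_e\psi_e)/t}.$$
All other factors are independent of $r$. The class $P_w(r)$ is the coefficient of $t^0$ in the sum over fixed loci.

If there is no vertex over $B_0$, only negative powers of $t$ occur. Otherwise the contribution is a sum of terms $(tr)^jt^{-k}Q(r)$, with $k\ge1$ and $Q$ polynomial. Such a term contributes to $t^0$ only when $j=k$, and is then divisible by $r$. In genus zero we have $j\le0$, so no term contributes.

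*Part 1.* All edge and node factors are series in $\psi$-classes and evaluation classes. It therefore suffices to treat $\psi_\infty^k$ on a rubber space with possibly disconnected domain. We claim that its pushforward to the product of the spaces of maps to $B$ is a sum of products of tautological classes.

Use induction on
$$\sum(2g_c-2+n_c+3\deg_c),$$
where $c$ runs over the connected components of the domain, $n_c$ counts all markings, and $\deg_c$ is the $\mathcal O(1,1)$-degree. This quantity is additive under gluing. It is zero on trivial cylinders and positive on stable vertices.

Take a large auxiliary integer $\rho$. Consider disconnected maps to $(P_\rho,B_\infty)$ with the same discrete data as the rubber space, except that each contact point of order $\kappa$ at the zero end becomes an orbifold marking of age $\kappa/\rho$. The equivariant pushforward of the virtual class has no negative powers of $t$.

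For large $\rho$, an unstable vertex over $B_0$ must join a single edge of degree $\kappa$ to a marking of age $\kappa/\rho$. So exactly one fixed-locus graph has no stable vertex over $B_0$. It contributes a nonzero constant times the given rubber class divided by $-t-\psi_\infty$. In every other graph the rubber part is absent or has a smaller induction quantity, so the contribution is tautological. Taking the coefficient of $t^{-k-1}$ proves the claim. ∎

## 5. Proof of Theorem A

Let $a$ be as in Theorem A, so that $\deg N=0$. Put $J=\{j:a_j<0\}$.

Let $S^\flat\subset S(N)$ be the locus where $\eta$ has no isolated zero at a smooth point of the curve. It is closed, because such a zero persists under deformation.

Let $U_0\subset U$ be the locus where $N$ is trivial. Since $\delta$ is surjective, $U_0$ is smooth over $M$ and has codimension $g$ in $U$. Let $Y^\circ\subset S(N)$ be the open substack where $\eta$ vanishes nowhere. It is a $\mathbb C^*$-torsor over $U_0$. Let $Y\subset S^\flat$ be its closure. Over smooth curves, $Y$ is the total space of the line bundle $\Lambda=\pi_*N$ on $U_0$.

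### Step 1. The constant term of $\Xi_r$

We claim that for large $r$,
$$\Xi_r=[Y]+r\,Q(r)\quad\text{in }A_*(S^\flat),\tag{4}$$
where $Q$ is a polynomial, and $Q=0$ if $g=0$.

The degree of $N$ on components is bounded. An isolated zero of $s^r$ at a smooth point has order at least $r$. So for large $r$ the general fibre of the degeneration maps into $S^\flat$.

For large $r$, every bubble vertex in (3) has $B_0$-degree zero. If it has edges, the degree of $N$ on it is $-\sum\kappa_e<0$. If it has none, its degree in $B$ is $\beta$. In both cases it is not contracted in $B$. Hence all contact points become nodes, and (T2) shows that the special fibre also maps into $S^\flat$.

Thus (3) holds in $A_*(S^\flat)$. By Lemma 5, every graph with a bubble vertex contributes a polynomial divisible by $r$, and contributes zero if $g=0$.

The remaining graph has one effective vertex and no edges. Its contribution has dimension $\dim U-g+1$. We bound its support using (T2).

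Consider curves with $l$ nodes and $c$ components, of geometric genera $g_1,\dots,g_c$. They form a locus of codimension $l$ in $U$. A twisted trivialization restricts the pullback of $N$ to the normalization to countably many values. Since $\delta$ is surjective, this imposes $\sum g_i$ further conditions. If $\eta$ is nonzero on $c_1$ components, it adds at most $c_1$ parameters. The dimension is therefore at most
$$\dim U-l-\sum g_i+c_1=\dim U-g+1-(c-c_1).$$
Only $c_1=c$ can contribute. In that case $\eta$ vanishes nowhere, because $\deg N=0$. Over $Y^\circ$, the relative moduli space is isomorphic to $Y^\circ$, which is smooth of the expected dimension. So the contribution is $[Y]$, proving (4).

### Step 2. Polynomiality

Let $E_J=\bigoplus_{j\in J}N|_{x_j}$, with the section $(\ell_j)=(\eta(x_j))$. Let $e_J$ be its localized Euler class. On $S^\flat\cap\{\ell_j=0\text{ for }j\in J\}$, the section $\eta$ vanishes identically near each $x_j$ with $j\in J$. It is therefore a section of $K$. Hence $\theta\circ e_J$ is defined on $A_*(S^\flat)$, independently of $r$.

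Put $b=a\bmod r$. Roots $L$ of $N$ correspond to roots $L(-\sum_Jx_j)$ of $K(-\sum b_ix_i)$. The evaluation sequence at the $x_j$ shows that $[S(L(-\sum_Jx_j))]^{\rm vir}$ is obtained from $[S(L)]^{\rm vir}$ by the localized Euler class of $(s(x_j))_{j\in J}$. Since $\ell_j=s(x_j)^r$, the projection formula and Proposition 4 give
$$r^p\,c^r(b)=\theta\,e_J(\Xi_r).$$

By (4), this is a polynomial in $r$ with constant term $\theta e_J[Y]$, and it is constant if $g=0$. By (2) with $D=g-1+p$, it remains to prove
$$\theta\,e_J[Y]=(-1)^{p-1}\,[\overline{\mathcal H}{}^{\rm res}_g(a)].\tag{5}$$

### Step 3. Residues as a cosection

Let $\widetilde Y$ be the normalization of $Y'$. For $j\in J$, let $C_j$ be the open part of the universal curve over $\widetilde Y$ consisting of the smooth points of the components containing $x_j$.

The map $C_j\to\widetilde Y$ is smooth with irreducible fibres. The divisor of $\eta$ on $C_j$ is vertical, so it is the pullback of the divisor of $\ell_j$. By normality,
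$$\eta=\ell_j\,u_j\quad\text{on }C_j,$$
where $u_j$ is a nowhere vanishing section of $N\otimes\pi^*(N|_{x_j})^{-1}$.

Put $Y_1=\{\ell_j=0\text{ for }j\in J\}\subset\widetilde Y$ and $Z=Y_1|_V$. Let $I$ be the ideal of $Z$ in $\widetilde Y$. Over $Y_1$, the section $\eta$ is a section of $K$. Over $Z$ we have $N=\omega(-\sum a_ix_i)$, so the residues
$$R_j=\operatorname{Res}_{x_j}u_j$$
form a section $R$ of $E_J^\vee$.

On the first-order neighbourhood of $Z$, the section $\eta$ is a meromorphic section of $K$. Its polar part at $x_j$ is that of $\ell_ju_j$. The connecting homomorphism from polar parts to $H^1(\omega)$ is the sum of residues. Thus the obstruction to extending $\eta|_Z$ holomorphically is, up to an overall sign, $\sum_j\ell_jR_j\in I/I^2$. By Lemma 3, for the appropriate sign,
$$(Z,\ E_J\oplus T,\ (\pm R,\sigma_\eta))$$
is a datum on $\widetilde Y$. By Lemma 1, $\theta e_J[Y]$ is the pushforward to $V$ of
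$$\zeta=[E_J\oplus T,(\pm R,\sigma_\eta)]\,[\widetilde Y].$$

The class $\zeta$ is supported where $R=0$. Every point of $\widetilde Y$ is a limit of smooth curves on which $\eta$ vanishes nowhere. By (T1), the bundle $N$ at that point has a twisted trivialization, proportional to $u_j$ on the component containing $x_j$.

The support of $\zeta$ therefore lies over the union of $\mathcal H^{\rm res}_g(a)$ and the locus in Lemma 2. The latter has too small a dimension to contribute. So the pushforward of $\zeta$ is a linear combination of the components of $\overline{\mathcal H}{}^{\rm res}_g(a)$, pulled back to $V$. Its coefficients can be computed over smooth curves.

### Step 4. Multiplicities

Over smooth curves, $\widetilde Y$ is the total space of $\Lambda$ on $U_0'$. The scheme-theoretic intersection $H=U_0'\cap V$ is the preimage of $\mathcal H_g(a)$. It is smooth by (S1).

If $p=0$, then $H$ has codimension $g-1$ in $V$, and $Z=\operatorname{Tot}\Lambda|_H$. The excess bundle has rank one. The cosection $\sigma_\eta$ is linear in $\eta$ and nonzero for $\eta\ne0$. It is therefore transverse to zero, and (1) gives $-[H]$.

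If $p>0$, then $H$ has codimension $g$ in $V$, so $U_0'$ and $V$ meet transversally. Here $Z=H$, with normal bundle $\Lambda\oplus T$. The excess bundle is $E_J/\Lambda$, of rank $p-1$. The cosection is the vector of residues of the differential, which is transverse to zero by (S2). So (1) gives multiplicity $(-1)^{p-1}$ along $\mathcal H^{\rm res}_g(a)$.

This proves (5) and Theorem A. ∎

**A check in genus one.** Take $a=(k,-k)$ with $k\ge2$. Witten's genus zero four-point numbers are $\frac1r\min_i\min(a_i,r-1-a_i)$. For large $r$, the genus one topological recursion relation gives
$$r\int_{\overline{\mathcal M}_{1,2}}\psi_1\,W^r_{1,2}(k,r-k)=\frac1{24}\sum_{c=0}^{r-2}\min(k-1,\,c,\,r-2-c)=\frac{(k-1)(r-1-k)}{24}.$$
The constant term is $-(k^2-1)/24$. This is minus the known integral of $\psi_1$ over $\overline{\mathcal H}_1(k,-k)$, as Theorem A predicts.

## 6. Proof of Theorem B

Fix $r$ and $0\le a_i\le r-2$. We may assume that $r$ divides $2g-2-\sum a_i$. Apply Section 3 with $b=a$. Then $S(N)\subset S(K)$, and Proposition 4 gives $c^r(a)=\theta(\Xi_r)$. We expand $\Xi_r$ by (3).

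### Reduction to stable graphs

Every effective vertex has nonzero degree in $B$. Otherwise it would have degree zero in $X$, since it avoids infinity. It would then have no edges and be the whole graph, contradicting $\beta\ne0$.

A bubble vertex whose projection to $B$ is unstable has genus zero, degree zero in $B$, and at most two special points. It contributes an evaluation class, and we delete it as follows.

* If it has two edges, join the two contact points.
* If it has one edge and one marking, the contact point becomes that marking.
* If it has one edge and no marking, the contact point becomes an extra marking, to be forgotten.

At every other bubble vertex, substitute a tautological expression given by Lemma 5.

It follows that $\Xi_r$ is a linear combination of pushforwards of classes
$$\gamma\cap Y_\Phi\in A_*(S(N)\times_MM_\Phi).$$
Here $\Phi$ is a stable graph of genus $g$ with the $n$ original legs and some extra legs, decorated with degrees and contact orders. The map $M_\Phi=\prod\overline{\mathcal M}_{g_u,n_u}\to M$ glues and forgets the extra legs. The graph is stable as a graph of curves because the domains in $U$ are stable.

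The class $\gamma$ is a monomial in $\psi$-classes and evaluation classes. The class $Y_\Phi$ is glued from the relative virtual classes at the effective vertices and the virtual classes of maps to $B$ at the other vertices.

By bivariance, we may compute $\theta$ after base change to $M_\Phi$ and take $\gamma$ outside. On $V_\Phi=V\times_MM_\Phi$, the two hyperplane classes of $B$ pull back to $c_1(N_1)$ and $c_1(N_2)$. Hence $\gamma$ restricts to the pullback of a tautological class on $M_\Phi$.

### Computation of $\theta(Y_\Phi)$

For an effective vertex $v$, define a vector $\mu_v$ indexed by its special points. Let $\kappa$ be the contact order at the point, with $\kappa=0$ at an ordinary marking. The entry of $\mu_v$ is $\kappa+a_i$ at $x_i$, is $\kappa$ at an extra leg, and is $\kappa-1$ at a node. All entries are nonnegative.

Let $c$ be the number of effective vertices. We claim that either $Y_\Phi'$ does not meet the locus over $V_\Phi$, so that $\theta(Y_\Phi)=0$, or
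$$\theta(Y_\Phi)=(-1)^c\prod_{v\ \rm effective}[\overline{\mathcal H}_{g_v}(\mu_v)]\times\prod_{u\ \rm other}[\overline{\mathcal M}_{g_u,n_u}],\tag{6}$$
pulled back to $V_\Phi$.

Over $V_\Phi$, when $C_v$ is smooth, we have
$$N|_{C_v}\big(-\textstyle\sum\kappa_eq_e\big)\cong\omega_{C_v}\big(-\sum_h\mu_{v,h}\,h\big).$$
By (T1), on singular $C_v$ the quotient of these two bundles has a twisted trivialization. By (T2), the class $\theta(Y_\Phi)$ is therefore supported where each $\omega_{C_v}(-\sum\mu_{v,h}h)$ has a twisted trivialization.

At an effective vertex, the relative virtual dimension exceeds that of maps to $B$ by $1-g_v$. So $\theta(Y_\Phi)$ has codimension $\sum_v(g_v-1)$ in $V_\Phi$. By Lemma 2, it suffices to compute its multiplicities where all the effective $C_v$ are smooth.

There, the conditions $N|_{C_v}\cong\mathcal O(\sum\kappa_eq_e)$ cut out a smooth locus of codimension $\sum g_v$ in $U\times_MM_\Phi$, since $\delta$ is surjective. On this locus, the sections with divisor $\sum\kappa_eq_e$ span a line bundle $\Lambda_v$.

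The class $Y_\Phi$ is the fundamental class of the total space of $\bigoplus\Lambda_v$. Indeed, it is supported on this total space, which is smooth of the expected dimension. Moreover, the glued moduli space maps isomorphically onto the dense open subset where every section is nonzero.

By (S1), the smooth locus above meets $V_\Phi$ in a smooth substack of codimension $\sum(g_v-1)$. The excess bundle $\bar E$ therefore has rank $c$. The map $\eta\mapsto\sigma_\eta$ is an injective linear map $\bigoplus\Lambda_v\to\bar E^\vee$, hence an isomorphism. The excess formula (1) now gives (6).

By (S3), the right side of (6) is tautological. Multiplication by $\gamma$ and pushforward along $M_\Phi\to M$ preserve tautological classes. Thus $c^r(a)$ is tautological, and by (2) so is $W^r_{g,n}(a)$. ∎
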